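\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{set}[thm]{Setting}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{mainexample}{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sG}{\mathscr G}
\newcommand{\sB}{\mathscr B}
\newcommand{\sH}{\mathscr H}
\newcommand{\bH}{\mathbf H}
\newcommand{\bW}{\mathbf W}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cO}{\mathcal O}
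\newcommand{\ch}{\mathrm{CH}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Sha}{\mathrm{III}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dv}{div}

\title[Conjecture (E) for Enriques surfaces of Lieberman type]{The local-to-global conjecture for zero-cycles on Enriques surfaces of Lieberman type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $S$ be an Enriques surface of Lieberman type over a number field. Assuming the finiteness of the Tate--Shafarevich groups of hyperelliptic Jacobians of dimension $3$, we prove Conjecture (E) for $S$: every adelic zero-cycle orthogonal to the Brauer group comes from a global one. We need no condition on the number field or on the reduction of $S$, and we do not assume Schinzel's hypothesis. The proof is a $2$-descent on the curves of genus $3$ lying on the twisted K3 covers of $S$.
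\end{abstract}
\maketitle

\section{Introduction}

For a smooth projective variety $V$ over a number field $k$, the adelic Chow group of zero-cycles is
\[
\ch_{0,\A}(V)=\prod_{v\nmid\infty}\ch_0(V_{k_v})\times\prod_{v\mid\infty}\ch_0(V_{k_v})/N_{\overline k_v/k_v}\ch_0(V_{\overline k_v}).
\]
The Brauer--Manin pairing and global reciprocity give a complex
\begin{equation}\tag{E}
\varprojlim_n\ch_0(V)/n\to\varprojlim_n\ch_{0,\A}(V)/n\to\Hom(\Br(V),\Q/\Z).
\end{equation}
Conjecture (E) predicts that this complex is exact. It goes back to Colliot-Th\'el\`ene--Sansuc \cite{CTS} and Kato--Saito \cite{KS}; see \cite{CT,Wit} for this formulation. It is known for curves whose Jacobian has finite Tate--Shafarevich group \cite{Sai89,Wit}, for conic bundles over $\PP^1$ \cite{Sal}, and for many other fibrations in rationally connected varieties \cite{HW}.

Much less is known for surfaces of nonnegative Kodaira dimension. The results of Ieronymou \cite{Ier} on K3 surfaces and of Balestrieri and Berg \cite{BB} on Enriques surfaces assume Skorobogatov's conjecture on rational points of K3 surfaces. Under the finiteness of Tate--Shafarevich groups, Swinnerton-Dyer's method \cite{CTSSD} gives the Hasse principle for certain Kummer varieties \cite{SSD,HS,Har,Mor}. Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CTSS} recently used it to find zero-cycles of degree $1$ on surfaces $y^2=f_1(x_1)f_2(x_2)$. These theorems impose conditions on the Galois action or on the primes of bad reduction, and they concern existence rather than the exactness of (E).

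Let $E_1,E_2$ be elliptic curves over $k$ with rational $2$-torsion that are not isogenous over $\overline k$, and let $P\in E_1[2]$ and $Q\in E_2[2]$ be nonzero. The map $(p,q)\mapsto(-p+P,q+Q)$ induces a free involution $\sigma$ of the Kummer surface $X$ of $E_1\times E_2$. Following Jaklitsch \cite{Jak}, we call $S=X/\sigma$ an Enriques surface of Lieberman type. Jaklitsch constructed nontrivial zero-cycles on these surfaces over $p$-adic fields and proposed the study of Conjecture (E) for them \cite[Remark 1.1]{Jak}. They are a natural test, because Harari and Skorobogatov \cite{HaSk} showed that the Brauer group does not control their rational points.

\subsection{Main Results}
We use the following case of the finiteness conjecture for Tate--Shafarevich groups.
\begin{itemize}
\item[(F)] For every hyperelliptic curve of genus $3$ over a finite extension of $k$, the Tate--Shafarevich group of its Jacobian has finite $2$-primary part.
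\end{itemize}

\begin{mainthm}[Theorem \ref{thm:main}]
Assume (F). Then Conjecture (E) holds for every Enriques surface $S$ of Lieberman type over $k$. In particular, the sequence
\[
A_0(S)\to\prod_vA_0(S_{k_v})\to\Hom(\Br(S),\Q/\Z)
\]
is exact.
\end{mainthm}

The double cover $X\to S$ defines a descent map $\delta:\ch_0(S_F)\to F^\times/F^{\times2}$ for every field $F\supset k$. Theorem 1 determines its image over $k$.

\begin{maincorollary}[Corollary \ref{cor:descent}]
Assume (F), and suppose that $\Br(S)=\Br_1(S)$. An element of $k^\times$ lies in $\delta(A_0(S))$ if and only if it lies in $\delta(A_0(S_{k_v}))$ for all $v$.
\end{maincorollary}

\begin{mainexample}[Section \ref{sec:examples}]
Assume (F). The adelic points of Harari and Skorobogatov, which cannot be approximated by rational points, are rationally equivalent at every place to a global zero-cycle of degree $1$. The $13$-adic zero-cycles constructed in \cite{Jak} come from zero-cycles over $\Q$.
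\end{mainexample}

The main step is Theorem \ref{thm:K3}, which produces zero-cycles of degree $1$ with prescribed local behavior on twists of $X$. We find them on curves of genus $3$. As in \cite{CTSS}, we arrange that the torsor $\Pic^1$ generates the kernel of the Cassels--Tate pairing on $\Sha[2]$. The idea of varying this pairing is due to Harpaz \cite{Har} and Morgan \cite{Mor}. Unlike those authors, we let the curve move in a linear system rather than in a family of quadratic twists. This supplies primes of multiplicative reduction of every type, which is why no hypothesis on $E_1$ and $E_2$ beyond the definition is needed.

Three difficulties result. The factors of the discriminant must take prime values. In the spirit of \cite{HSW} we use linear patterns of primes, but our forms are not covered by the counting theorem of Kai \cite{Kai}; we treat them in Section \ref{sec:primes}. Next, the residue symbols between these primes cannot be prescribed, so we set up the descent to depend on only one combination of them. Finally, we handle that last sign by constructing four curves at once, one of which must have the right sign.

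\begin{rem}
Theorem 1 is conditional on (F), which is used once, in Step 4 of the proof of Theorem \ref{thm:K3}. The method needs curves whose Jacobians have constant $2$-torsion, and it does not reach general Enriques surfaces.
\end{rem}

\subsection{Notation and Conventions}
We write $A_0$ for the degree zero part of $\ch_0$, $\overline V$ for the base change of $V$ to an algebraic closure, and $\Br_1(V)$ for the kernel of $\Br(V)\to\Br(\overline V)$. The cycle class of a zero-cycle on a surface is taken in $H^4(-,\mu_2^{\otimes2})$ and denoted by $\cl$. Finite sets $\Sigma$ of places contain the archimedean and $2$-adic places, and $\cO_\Sigma$ is the ring of $\Sigma$-integers. Residue symbols, Hilbert symbols and local cup products take values in the additive group $\F_2$.

\section{Background on Enriques Surfaces of Lieberman Type and Preliminary Results}

\subsection{Equations}
Choose equations $E_1:y^2=x(x-a)(x-b)$ and $E_2:y'^2=x'(x'-a')(x'-b')$ in which $P$ and $Q$ are the points $(0,0)$. Put
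\[
D=ab,\qquad s=x+D/x,\qquad r=s^2-4D,
\]
define $D',s',r'$ in the same way, and let $f=(s-a-b)(s'-a'-b')=(yy'/xx')^2$. Then
\[
k(X)=k(s,s')(\sqrt r,\sqrt{r'},\sqrt f),
\]
and $\sigma$ fixes $s,s'$ and changes the sign of each square root. Thus $k(X)=k(S)(\sqrt f)$, and $\delta$ is evaluation of $f$.

The map $(x,x')$ presents $X$ as the minimal resolution of a double cover of $\PP^1\times\PP^1$ branched along four lines of each ruling. Let $\Xi\subset X$ be the union of the $8$ ramification curves and the $16$ exceptional curves. It is a connected union of copies of $\PP^1_k$ meeting at $k$-points, and $\sigma$ stabilizes none of them. Since $E_1$ and $E_2$ are not geometrically isogenous, these curves generate $\Pic(\overline X)$ (see \cite{HaSk,SZ}), so $\Pic(X)=\Pic(\overline X)$. Fix $o\in\Xi(k)$ and denote its image in $S$ by $o$ as well. The function $f$ is invertible on the complement $S^\circ$ of the image of $\Xi$.

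\begin{lem}\label{lem:BrS}
Let $F\supset k$ be a field.
\begin{enumerate}
\item The group $\Br_1(S_F)$ is generated by $\Br(F)$ and the classes $(e,f)$ with $e\in F^\times$.
\item If $D$ or $D'$ is not a square in $F$, then $\Br(S_F)=\Br_1(S_F)$.
\item If both are squares, then $A_0(S_F)$ and $\Br(S_F)/\Br(F)$ are killed by $2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The Galois action on $\Pic(\overline S)/\langle K_S\rangle\subset\Pic(\overline X)$ is trivial. Hence $H^1(F,\Pic\overline S)$ is a quotient of $H^1(F,\langle K_S\rangle)$.

(2) By Poincar\'e duality, $H^2(\overline S,\Q/\Z(1))=\Hom(\Pic\overline S,\Q/\Z)$. A transcendental Brauer class therefore gives a Galois invariant homomorphism that is nonzero on $K_S$. The two half-fibers $s=\pm2\sqrt D$ differ by $K_S$, so they cannot be conjugate. The same holds for $D'$.

(3) The extension $F(S)/F(s,s')$ is biquadratic, and its intermediate fields are generated by $\sqrt{rf}$, $\sqrt{r'f}$ and $\sqrt{rr'}$. The first two are rational over $F$ because $f$ is linear in each variable. The third is the function field of a conic bundle over $\PP^1$ with a section, so it is rational too. Each of the three involutions thus acts by $-1$ on both groups, and their product is the identity.
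\end{proof}

Recall that $\Br(\overline S)=\Z/2\Z$. By the lemma we can fix $\beta\in\Br(S)[2]$ generating $\Br(S)/\Br_1(S)$. We take $\beta=0$ if this quotient is trivial.

\subsection{Chow Groups}
The group $A_0(S_F)$ is torsion for every $F$ by \cite{BKL}, and $A_0(S)$ is finite by Colliot-Th\'el\`ene and Raskind \cite{CTR}.

\begin{prop}\label{prop:local}
Let $F$ be a completion of $k$. Then $2A_0(S_F)=0$, and $\cl$ is injective on $A_0(S_F)$. If $D$ or $D'$ is not a square in $F$, then $\delta$ is injective on $A_0(S_F)$.
\end{prop}
\begin{proof}
If $F$ is $p$-adic, then $A_0(S_F)\to\Hom(\Br(S_F),\Q/\Z)$ is injective by Saito's theorem for surfaces with $p_g=q=0$ \cite[Theorem A]{Sai91}. The assertions then follow from Lemma \ref{lem:BrS}.

If $F=\R$, a class in $A_0(S_\R)$ is determined by its degrees modulo $2$ on the components of $S(\R)$, and these are determined by its cycle class \cite{CTSch}. If $D$ or $D'$ is negative, then $r$ or $r'$ is positive, so $S(\R)$ is the image of $X(\R)$. The latter is connected, since each of its components meets $\Xi(\R)$. Hence $A_0(S_\R)=0$.
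\end{proof}

\section{Brauer Groups of the Twisted K3 Covers}

Let $L/k$ be a finite extension, let $u\in L^\times$ be a nonsquare, and put $K=L(\sqrt u)$. Let $Y$ be the twist of $X_L$ by $u$ with respect to $\sigma$. It is the \'etale double cover $f=ut^2$ of $S_L$. We write $\pi$ both for $Y\to S$ and for $X\to S$.

The divisor of $\sqrt f$ is $\sigma$-invariant and supported on $\Xi$, so it has the form $\mathcal N+\sigma\mathcal N$. Therefore
\[
\omega=(u,t)
\]
belongs to $\Br_1(Y)$. The map $\Br(\overline S)\to\Br(\overline X)$ is injective (\cite{HaSk}, see also \cite[Proposition 3.3]{Jak}). So the Hochschild--Serre differential
\begin{equation}\label{eq:d2}
H^1(\langle\sigma\rangle,\Pic X)\to H^3(\langle\sigma\rangle,k^\times)=\{\pm1\}
\end{equation}
is injective. It sends $\mathcal N$ to $\sigma(\sqrt f)/\sqrt f=-1$. Hence it is bijective, and $\omega$ generates $\Br_1(Y)/\Br(L)$.

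\begin{prop}\label{prop:BrY}
There is a finite Galois extension $k'/k$ with the following property. If $L\otimes_kk'$ is a field in which $u$ is not a square, then the $2$-primary part of $\Br(Y)/\Br(L)$ is generated by $\omega$ and $\pi^*\beta$.
\end{prop}
\begin{proof}
The covering $\overline X\to S$ has group $\Gal(\overline k/k)\times\langle\sigma\rangle$. Its spectral sequence has a differential $d_2$ from the invariants of $\Br(\overline X)$ to $H^2(\Gal(\overline k/k)\times\langle\sigma\rangle,\Pic X)$. Choose $k'$ so that the action on $\Br(\overline X)[4]$ factors through $G=\Gal(k'/k)\times\langle\sigma\rangle$, and so that the finitely many classes $d_2(\alpha)$ with $2\alpha=0$ are inflated from $G$. The hypothesis says that $\Gal(\overline L/L)$, which acts on $\overline Y=\overline X$, surjects onto $G$.

Let $\alpha\in\Br(\overline X)$ be the image of a $2$-primary class of $\Br(Y)$. Since $p_g(S)=0$, the involution $\sigma$ acts by $-1$ on $\Br(\overline X)$. No multiple of $\alpha$ can then have order $4$, so $2\alpha=0$. Inflation is injective on $H^2$ with coefficients in a lattice, so $d_2(\alpha)=0$.

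Restricting to $\Gal(\overline k/k)$ and using $X(k)\ne\emptyset$, we lift $\alpha$ to $\alpha_0\in\Br(X)$. The class $\sigma^*\alpha_0-\alpha_0$ lies in $\Br_1(X)=\Br(k)$. It is zero because $\alpha_0$ is constant on $\Xi(k)$. In the spectral sequence of $X\to S$ we now have $d_2(\alpha_0)=0$, and $d_3(\alpha_0)$ lies in the cokernel of \eqref{eq:d2}, which is zero. So $\alpha$ comes from $\Br(S)$.
\end{proof}

We call $(L,u)$ \emph{general} if it satisfies this hypothesis and $L$ has a complex place. Choose lifts $\tilde\omega\in H^2(Y,\mu_2)$ and $\tilde\beta\in H^2(S,\mu_2)$ of $\omega$ and $\beta$, and put
\[
\Pi=\langle\tilde\omega,\pi^*\tilde\beta\rangle\subset H^2(Y,\mu_2).
\]
Let $C$ be the pullback of $\cO(1,1)$ to $\overline Y$. It is also the pullback from $\overline S$ of the sum $\Lambda$ of the half-fibers $s=2\sqrt D$ and $s'=2\sqrt{D'}$. Over $\overline L$, the class $\tilde\omega$ is that of $\mathcal N$ plus a pullback from $\overline S$, and $\mathcal N\cdot C=0$. Hence every element of $\Pi$ has even intersection with $C$.

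\section{Matrices with Prescribed Prime Values}\label{sec:primes}

We use the following theorem of Kai \cite{Kai}. Let $\mathfrak a$ be a fractional ideal of a number field, let $N$ be large, and put $R=\exp((\log N)^{1/10})$. Let $\Lambda^{\mathfrak a}(x)$ be the von Mangoldt function of the ideal $x\mathfrak a^{-1}$. Its Cram\'er model $\Lambda^{\mathfrak a}_R(x)$ is a normalizing constant of size $\asymp\log R$ if $x\mathfrak a^{-1}$ is coprime to all rational primes below $R$, and is zero otherwise. Then for all $s$ and $A$, the Gowers norm over the elements of $\mathfrak a$ of size at most $N$ satisfies
\begin{equation}\label{eq:Kai}
\|\Lambda^{\mathfrak a}-\Lambda^{\mathfrak a}_R\|_{U^s}\ll(\log N)^{-A}.
\end{equation}
The same $R$ may be used at all scales $N(\log N)^{O(1)}$.

The forms in the next proposition are not controlled by Gowers norms on any single hyperplane where the determinant factors. We recover this control by averaging over hyperplanes, as in the concatenation method of Tao and Ziegler \cite{TZ}.

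\begin{prop}\label{prop:primes}
Let $K/L$ be a quadratic extension of a number field with a complex place. Let $\ell_j(g)=\det(g\alpha_j,\beta_j)$ for $1\le j\le m$, where $\alpha_j,\beta_j\in K^2$ are $\Sigma$-integral and not proportional to vectors of $L^2$. Assume that:
\begin{itemize}
\item the kernels of the maps $\ell_j:M_2(L)\to K$ intersect pairwise in $0$;
\item for each $q\notin\Sigma$, all the $\ell_j$ are units at some element of $GL_2(\cO_q)$.
\end{itemize}
For each noncomplex $v\in\Sigma$, let $d_v\in L_v^\times$, and let $g_v\in GL_2(L_v)$ be such that all $\ell_j(g_v)$ are invertible. Then there are $g\in M_2(\cO_\Sigma)$ and $d,d'\in\cO_\Sigma$ with $\det g=dd'$ such that:
\begin{enumerate}
\item $(g,d)$ is arbitrarily close to $(g_v,d_v)$, up to a positive scalar at the real places;
\item $d$, $d'$ and the $N_{K/L}\ell_j(g)$ generate distinct prime ideals of $\cO_\Sigma$.
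\end{enumerate}
\end{prop}

\begin{proof}
\underline{Step 1: Parametrization.} If $g$ has columns $\eta,\xi$, then $\ell_j(g)=\lambda_j(\xi+\Theta_j\eta)$. Here $\lambda_j:L^2\to K$ is an isomorphism, under which $\Theta_j$ is multiplication by an element of $K\setminus L$. So $\Theta_j$ has no eigenvector in $L^2$, and the first assumption says that $\Theta_i-\Theta_j$ is invertible for $i\ne j$. By the second assumption we may enlarge $\Sigma$. We let its finite places be those above the primes $p\le p_0$, with $p_0$ so large that each $\lambda_j$ is an isomorphism over $\cO_\Sigma$.

By strong approximation there is $(z_0,z_\infty)\in SL_2(\cO_\Sigma)$ with $d_vz_0$ close to the first column of $g_v$. Put $z_y=z_0+yz_\infty$ and consider
\[
g=(dz_y,\xi),\qquad d'=\det(z_y,\xi).
\]
Let $n=[L:\Q]$ and $T=(\log N)^B$, where $B$ will be chosen large. By the pigeonhole principle there is a set $\mathcal Y\subset\cO_L$ of at least $T$ elements that are small at the noncomplex places of $\Sigma$ and have size at most $T^{c_0}$, for a constant $c_0$.

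Let $d$ and $\xi$ range over sets $\mathcal D$ and $\mathcal X$ defined as follows. We impose congruences that ensure (1) at the finite places. At the real places we require $d/N$ and $\xi/N$ to be close to $d_v$ and to the second column of $g_v$. At the complex places we require $|d|\le NT^{-c_0}$ and $|\xi|\le N$. Then $g$ has size $O(N)$, and the $\Sigma$-parts of the ideals generated by $d,d',\ell_j(g)$ are constant. Define
\[
\mathcal E=\mathbb E_{y\in\mathcal Y}\,\mathbb E_{d\in\mathcal D}\,N^{-2n}\sum_{\xi\in\mathcal X}F(d)F'(d')\prod_jF_j(\ell_j(g)),
\]
where $F,F',F_j$ are the von Mangoldt functions attached to these $\Sigma$-parts.

\underline{Step 2: The main term.} Replace all the functions by their Cram\'er models. For fixed $y$, each of the $m+2$ forms is surjective modulo every $p>p_0$. So we sieve out a proportion $O(1/p)$ of the residue classes, which is less than $1/2$ if $p_0$ is large. The fundamental lemma of sieve theory gives a lower bound $(\log N)^{-c_1}$ for the resulting average, with $c_1$ independent of $B$.

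\underline{Step 3: The error terms.} We replace the functions one at a time. After dividing by $(\log N)^{m+2}$, we may assume that all are bounded and that one satisfies \eqref{eq:Kai}. We show that then $\mathcal E\ll T^{-c}$ with $c>0$ independent of $B$.

We use the generalized von Neumann inequality, proved as in \cite[Appendix C]{GT}. Consider an average of $\prod_iG_i(\psi_i)$ over a lattice coset in a convex body. Suppose that the $G_i$ are bounded, that the linear maps $\psi_i$ have coefficients of height $T^{O(1)}$, and that the body has dimensions $NT^{\pm O(1)}$. If $\psi_0$ is rationally surjective on $\ker\psi_i$ for every $i\neq0$, then the average is $\ll T^{O(1)}\|G_0\|_{U^s}^c$ for some $s$ and $c>0$. (One reduces modulo a prime of size $NT^{O(1)}$, expands a smoothed cutoff in a Fourier series, and applies Cauchy--Schwarz along each $\ker\psi_i$.)

For fixed $y$ this applies with $\psi_0=d$ and with $\psi_0=d'$, because $\det(z_y,\Theta_jz_y)\ne0$. It remains to treat the case where $F_1$ satisfies \eqref{eq:Kai}.

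Put $x_j=\xi+d\Theta_jz_y$; these vectors lie in a fixed lattice. Take $x_2$ as summation variable and apply Cauchy--Schwarz. This removes $F_2$ and produces two copies of $(y,d,\xi)$ sharing the value of $x_2$. Call one of them the principal copy. Repeat with the vector $x_3$ of the principal copy, duplicating all the other variables, and so on up to $x_m$. We bound $|\mathcal E|^{2^{m-1}}$ by an average over $2^{m-1}$ independent elements of $\mathcal Y$ of inner averages of the above type. Each inner average is $O(1)$.

The only factors left in the principal copy are $F$, $F'$ and $F_1$. Its vector $x_1$ is surjective on the kernels of its forms $d$ and $d'$. Any other form $\psi$ is a function of one principal vector $x_j$ with $j\ge2$ and of the nonprincipal variables $d$. Its coefficients involve only nonprincipal $y$. Either $\psi$ takes values in $L$, or it is $x_j$ plus a nonzero linear function of those variables $d$. In both cases $x_j$ ranges, on $\ker\psi$, over a nonzero subspace $P_\psi\subset L^2$ independent of the principal $y$. Hence $x_1$ ranges over
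\[
P_\psi+L\,(\Theta_1-\Theta_j)z_y,
\]
which is $L^2$ for all but at most one principal $y$. So the von Neumann inequality applies to all but a proportion $O(1/T)$ of the inner averages. This gives the bound.

Taking $B$ large, we get $\mathcal E\gg(\log N)^{-c_1}$ for the von Mangoldt functions. Prime powers, primes of degree $2$ over $L$, and coincidences between the primes contribute $O(N^{-c})$. Indeed, an ideal has only $(\log N)^{O(1)}$ generators in our ranges, and none of the forms is a function of another.
\end{proof}

\section{Curves of Genus Three on the Twisted K3 Covers}\label{sec:family}

\begin{set}\label{set}
Let $(L,u)$ be general, and assume that $Y$ has points in all completions of $L$. The twisted forms of the two factors $\PP^1$ are then isomorphic to $\PP^1_L$. So $Y$ is the minimal resolution of $w^2=F(\xi)G(\zeta)$, where $F$ and $G$ are binary quartic forms over $L$. Their roots $\alpha_i$ ($i\in I$) and $\beta_j$ ($j\in I'$) are vectors in $K^2$, which we choose to be permuted by $\Gal(K/L)$. The action on $I$ and on $I'$ is free.
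\end{set}

\subsection{The Family and its N\'eron Model}
For $g\in M_2=\A^4$, let $C_g\subset Y$ be given by $\det(g\xi,\zeta)=0$. The total space $\mathcal C$ of this family is a vector bundle over $Y$. Put $\ell_{ij}=\det(g\alpha_i,\beta_j)$ and $\ell_0=\det g$. Let $U$ be the open set where none of these $17$ functions vanishes, and $U^+$ the open set where at most one does.

Over $U$ the curve $C_g$ is $w^2=F(\xi)G(g\xi)$, of genus $3$. Let $J$ be the relative Jacobian. Then $J[2]$ is the pullback of a Galois module $M$ over $L$, the group of even subsets of $I\sqcup I'$ modulo complements. The Weil pairing $\langle\ ,\ \rangle$ is the parity of the intersection.

The divisor $U^+\setminus U$ has nine components $Z_e$. One is $\ell_0=0$, and we put $K_0=L$ and $m_0=I\in M$. The others correspond to the eight Galois orbits of pairs $(i,j)$. For these we choose a representative and put $K_e=K$, $\ell_e=\ell_{ij}$ and $m_e=\{i,j\}$. Each $Z_e$ is geometrically irreducible over $K_e$. For $x\in H^1(L,M)$ we write $x_e=\langle x,m_e\rangle\in K_e^\times/K_e^{\times2}$.

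Over $Z_e$ the curve has two smooth components meeting in two nodes, each with smoothing parameter $\ell_e$. For $e\ne0$ one component is an exceptional curve, and for $e=0$ both have genus $1$. The nodes are defined over the double cover of $Z_e$ given by a function $\tau_e$. Expanding $F(\xi)G(g\xi)$ at its double root shows that, modulo squares,
\begin{equation}\label{eq:tau}
\tau_e=(\text{constant})\cdot\det g\quad(e\ne0),\qquad\text{while}\quad\tau_0=F(\ker g)\,G(\operatorname{im}g).
\end{equation}

Let $\cJ^0=\Pic^0_{\mathcal C/U^+}$. Following the Weierstrass points to the two components, we see that $\cJ^0[2]=m_e^\perp$ along $Z_e$. So $m_e$ is the point of order $2$ of the toric part. Since $\mathcal C$ is regular, $\cJ=(\cJ^0\times M)/\cJ^0[2]$ is the N\'eron model of $J$ \cite[Chapter 9]{BLR}. That is, it is the direct image of $J$, and it restricts to the N\'eron model on every trait transverse to $Z_e$. There are exact sequences of \'etale sheaves
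\begin{equation}\label{eq:Neron}
0\to\cJ^0\to\cJ\to\bigoplus_e(\Z/2)_{Z_e}\to0,\qquad0\to M\to\cJ\xrightarrow{2}\cJ^0\to0.
\end{equation}
The first defines a map
\[
\kappa=(\kappa_e):H^1(U^+,\cJ)\to\bigoplus_eH^1(Z_e,\Z/2).
\]
Let $\sB$ be the $2$-primary part of its kernel. Note that $H^1(U^+,\cJ)$ injects into $H^1(L(U),J)$.

Let $\sG\subset H^1(U,M)$ be generated by $H^1(L,M)$ and the classes $\gamma_e=\Cor_{K_e/L}(\ell_e\otimes m_e)$. It consists of the classes whose residue along each $Z_e$ is $0$ or $m_e$. By the Picard--Lefschetz formula, the Kummer class of a point $m\in M$ has residue $\langle m,m_e\rangle m_e$. So elements of $\sG$ are Kummer classes \'etale locally on $U^+$, and $\sG$ maps to $H^1(U^+,\cJ)$. For $x\in H^1(L,M)$ we have $\kappa_e(x)=x_e$.

Let $\sG_0$ be the kernel of $\kappa$ on $\sG$. It is finite, since its constant classes vanish over $K$. It contains the class $\tilde c$ of the torsor of odd subsets of $I\sqcup I'$, whose image in $\sB$ is $c=[\Pic^1]$.

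\subsection{Local Conditions}
For $g\in U(L_v)$, let $W_v\subset H^1(L_v,M)$ be the image of $J_g(L_v)/2$. It is its own orthogonal complement, and it is locally constant in $g$.

Let $q$ be a prime outside a finite set $\Sigma_1$ such that the objects above extend over $\cO_{\Sigma_1}$. We call $g$ \emph{good} at $q$ if $g\in U(\cO_q)$; then $W_q$ is the unramified subgroup $H^1_\ur$. We say that $g$ has \emph{type $e$} at $q$ if $g\in U^+(\cO_q)$ meets $Z_e$ transversally, in a point $\bar g$. In this case $H^1(\cO_q,\cJ_g)=\F_2$ by Lang's theorem, and the map $H^1_\ur\to H^1(\cO_q,\cJ_g)$ is the residue symbol of $x_e$. By duality, both $W_q$ and $H^1_\ur$ have index $2$ in
\[
W_q^+=W_q+H^1_\ur=H^1_\ur+\langle\varpi\otimes m_e\rangle,
\]
where $\varpi$ is a uniformizer. Let $\Delta_q$ and $\partial_q$ be the linear forms on $W_q^+$ with kernels $W_q$ and $H^1_\ur$ respectively. Then
\begin{equation}\label{eq:hyp}
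x\cup y=\partial_q(x)\Delta_q(y)+\Delta_q(x)\partial_q(y)\qquad(x,y\in W_q^+).
\end{equation}
If $\Gamma\in H^1(U^+,\cJ)$ extends over $\cO_{\Sigma_1}$, then $\Gamma(g)\in W_q^+/W_q$, and
\begin{equation}\label{eq:Delta}
\Delta_q(\Gamma(g))=\kappa_e(\Gamma)(\bar g),\qquad\Delta_q(\varpi\otimes m_e)=\tau_e(\bar g).
\end{equation}
For the second formula, note that $\varpi\otimes m_e$ comes from $H^1$ of the torus in the Raynaud extension. This group vanishes if the torus is split. Otherwise it is generated by $\varpi\otimes m_e$ and maps isomorphically to $H^1$ of the component group.

\subsection{Unramified Classes}
An element $\tilde\gamma\in\Pi$ has degree zero on the curves $C_g$, so it defines a class $[\tilde\gamma]\in H^1(U,M)$. A \emph{half} of $\gamma\in\sB$ is a class $\Gamma\in H^1(U^+,\cJ)$ with $2\Gamma=\gamma$.

\begin{lem}\label{lem:unram}
\begin{enumerate}
\item Every element of $\sB$ is the image of a class in $[\Pi]+\langle\tilde c\rangle$. In particular $2\sB=0$. Moreover $c\ne0$.
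\item Let $\gamma\in\sB$. If $\gamma$ vanishes at a point of $U(L_v)$ for every $v$, then it has a half.
\item Let $\Gamma$ be a half of a class that vanishes over $\overline L$, and let $\gamma'=x+\sum n_e\gamma_e\in\sG_0$ with $x\in H^1(L,M)$. Then some class in $\Br(U)[2]$ has residue $n_e\kappa_e(\Gamma)$ along $Z_e$ for all $e$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Lift $\gamma\in\sB$ to $H^1(U^+,\cJ^0)$. By the Leray spectral sequence, the obstruction for its image in $H^1(U^+,\Pic_{\mathcal C/U^+})$ to come from $\Br(\mathcal C_{U^+})$ lies in $H^3(U^+,\G_m)=H^3(U^+,\Q/\Z(1))$. The complement of $U^+$ in $\A^4$ has codimension $2$, so $\overline{U^+}$ has no cohomology with coefficients in $\Q/\Z(1)$ in degrees $1$ and $2$. As $H^3(L,\G_m)=0$, the obstruction is detected over $\overline L$. There it vanishes, because the ramification curves give sections. By purity $\Br(\mathcal C_{U^+})=\Br(\mathcal C)=\Br(Y)$. The kernel of $H^1(L(U),J)\to H^1(L(U),\Pic)$ is $\langle c\rangle$, so the first claim follows from Proposition \ref{prop:BrY}.

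The Picard group of the generic curve over $\overline L(U)$ is a quotient of $\Pic(\overline Y)$, so it is generated by the Weierstrass points. Its classes of degree $1$ are thus the odd subsets of $I\sqcup I'$ modulo complements. None is Galois invariant, so $c\ne0$.

(2) By \eqref{eq:Neron}, the obstruction lies in $H^2(U^+,M)=H^2(L,M)$. It vanishes at every place. Since $M$ is self-dual and split by a cyclic extension, it vanishes by Poitou--Tate duality.

(3) Over $\overline L$ we have $2\Gamma=0$. So $\Gamma$ comes from a class $\Theta\in H^1(\overline U,M)$ whose residue along each component is a multiple $n'_em_e$. The residue of $\Theta\cup\gamma'$ along that component is $n_e\kappa_e(\Theta)+n_e'\kappa_e(\gamma')=n_e\kappa_e(\Gamma)$. Hence the family $(n_e\kappa_e(\Gamma))$ is a cycle in the Gersten complex of $\A^4_L$, as this can be checked over $\overline L$. It is a boundary by homotopy invariance \cite{Rost}.
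\end{proof}

\subsection{Quadratic Forms}
The theta group of twice the principal polarization of $J_g$ defines a quadratic form $Q_g:H^1(-,M)\to\Br(-)$. Its bilinear form is the cup product, and it vanishes on Kummer classes \cite[\S4]{PR12}. It is killed by $2$, since the hyperelliptic class is a rational theta characteristic \cite{PR11}.

Fix $g_0\in U(L)$. The Baer difference of the theta groups of $J$ and $J_{g_0}$ is a commutative extension of $M$ by $\G_m$ over $U$. It corresponds to a class $\gamma_Q\in H^1(U,M)$ with
\[
Q_g(x)=Q_{g_0}(x)+\gamma_Q(g)\cup x.
\]
We enlarge $\Sigma_1$ so that $g_0$ is good and $\gamma_Q$ is defined outside it.

\begin{lem}\label{lem:Q}
We have $\gamma_Q\in\sG$, and $\kappa_e(\gamma_Q)$ is $\tau_e$ times a constant. If $g$ has type $e$ at $q$ and $x\in W_q^+$ is ramified, then $Q_{g_0}(x)=\Delta_q(x)+\Delta_q(\gamma_Q(g))$.
\end{lem}
\begin{proof}
Both forms vanish on $W_q\cap H^1_\ur$, so $\gamma_Q(g)$ lies in its orthogonal complement $W_q^+$. This shows that $\gamma_Q\in\sG$. Choose $y\in H^1_\ur$ with $x+y\in W_q$. By \eqref{eq:hyp},
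\[
0=Q_g(x+y)=Q_{g_0}(x)+x\cup y+\gamma_Q(g)\cup(x+y)=Q_{g_0}(x)+\Delta_q(x)+\Delta_q(\gamma_Q(g)).
\]
Taking $x=\varpi\otimes m_e$, we see that $\tau_e(\bar g)+\kappa_e(\gamma_Q)(\bar g)$ does not depend on $\bar g$. By the Lang--Weil estimates, the class $\tau_e+\kappa_e(\gamma_Q)$ is constant.
\end{proof}

\section{Selmer Groups and Zero-Cycles of Degree One}

\begin{thm}\label{thm:K3}
Assume \textup{(F)}. In Setting \ref{set}, let $(R_v)$ be an adelic point of $Y$ that avoids the exceptional curves and is orthogonal to $\omega$ and $\pi^*\beta$. Let $\Sigma_0$ be a finite set of places of $L$. Then there are a zero-cycle $R$ of degree $1$ on $Y$ and a class $\tilde\gamma\in\Pi$ such that
\[
\cl(R-R_v)\in\big(\tilde\gamma+\Br(L_v)[2]\big)\cup C\qquad\text{for all }v\in\Sigma_0.
\]
\end{thm}

\subsection{Admissible Matrices}
Fix a half of each element of the finite group $\sB$ that has one, and fix Brauer classes as in Lemma \ref{lem:unram}(3). Take $\Sigma_1\supset\Sigma_0$ so large that:
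\begin{itemize}
\item these classes, $\sG_0$, $\Pi$ and the objects of Section \ref{sec:family} extend over $\cO_{\Sigma_1}$;
\item the rings of $\Sigma_1$-integers of $L$ and $K$ are principal;
\item the residue fields outside $\Sigma_1$ have more than $100$ elements.
\end{itemize}
For $v\in\Sigma_1$ choose $g_v\in U(L_v)$ with $R_v\in C_{g_v}$. Put
\[
\bH=\bigoplus_{v\in\Sigma_1}H^1(L_v,M),\qquad\bW=\bigoplus_{v\in\Sigma_1}W_v,\qquad\bQ=\sum_{v\in\Sigma_1}Q_{g_v}.
\]
Evaluation at the $g_v$ maps $\sG$ to $\bH$. Let $B$ be the image of $\sG_0$, let $\sH\subset\sG_0$ be the preimage of $\bW$, and let $H$ be the image of $\sH$ in $\sB$. By Lemma \ref{lem:unram}, $H$ has a basis $c_1=c,c_2,\dots$ with halves $\Gamma_1,\Gamma_2,\dots$. Each $\Gamma_i$ is an $M$-covering of the torsor $c_i$. For a point $y$ of that torsor, let $\theta_i(y)\in H^1(-,M)$ be the class of its fiber. Translating $y$ by a point of $J$ adds the Kummer class of that point to $\theta_i(y)$.

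Call $g\in U(L)$ \emph{admissible} if it is good or of some type at every $q\notin\Sigma_1$, and close to $g_v$ at every noncomplex $v\in\Sigma_1$, up to a positive scalar when $v$ is real. Here close means that the locally constant objects above are unchanged. We then move $R_v$ slightly so that it lies on $C_g$; this does not change its cycle class.

Let $g$ be admissible. The curve $C_g$ has points everywhere locally, by the Weil bound. So the Cassels--Tate pairing $\langle\ ,\ \rangle_{CT}$ of $J_g$ is alternating \cite{PS}. By \eqref{eq:Delta}, $\sH$ specializes into the $2$-Selmer group $\Sel(J_g)$. For $x\in\Sel(J_g)$ and local points $y_v$ of the torsor $c_i$, the definition of the pairing \cite[I.6.9]{Milne} and \eqref{eq:hyp} give
\begin{equation}\label{eq:CT}
\langle c_i,x\rangle_{CT}=\sum_v\theta_i(y_v)\cup x=\sum_{v\in\Sigma_1}\theta_i(y_v)\cup x+\sum_{q\notin\Sigma_1}\partial_q(x)\Delta_q(\Gamma_i(g)).
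\end{equation}

\begin{lem}\label{lem:CT}
The form induced on $H$ by the Cassels--Tate pairing does not depend on the admissible matrix $g$. Its radical $H_0$ contains $c$.
\end{lem}
\begin{proof}
Pairing with $c=[\Pic^1]$ is the Brauer--Manin pairing with an adelic point of $C_g$. By Lemma \ref{lem:unram}(1) and the hypothesis on $(R_v)$, it vanishes on $H$.

The space $H/\langle c\rangle$ has dimension at most $2$. If equality holds, some nonzero element is represented by a class that vanishes over $\overline L$. Apply \eqref{eq:CT} to this class, with $x=\gamma'(g)$ for $\gamma'\in\sH$. The term at $q$ is the invariant of $\mathcal A(g)$, where $\mathcal A$ is the Brauer class of Lemma \ref{lem:unram}(3). By reciprocity, the pairing is a sum of locally constant terms over $\Sigma_1$.
\end{proof}

\subsection{Auxiliary Primes}
We cannot control the residue symbols among the primes given by Proposition \ref{prop:primes}. The next lemma constructs classes, unramified at those primes, that will exclude ramification there by reciprocity.

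\begin{lem}\label{lem:aux}
Let $\bar x_1,\dots,\bar x_n\in\bH$ span a subspace on which $\bQ$ vanishes. Let $\psi_j$ be linear forms on $H$. Let $\phi_j$ be linear forms on $\sG$ that vanish on $H^1(L,M)$ and on $\gamma_Q$, and satisfy $\phi_j(\gamma)=\bar x_j\cup\gamma$ for $\gamma\in\sG_0$.

Then there are a finite set $\Sigma\supset\Sigma_1$, a matrix $g_q$ of some type at each $q\in\Sigma\setminus\Sigma_1$, and classes $x_j\in H^1(\cO_\Sigma,M)$ lifting $\bar x_j$, with the following properties.
\begin{enumerate}
\item We have $x_j\in W_q$ for $q\in\Sigma\setminus\Sigma_1$. Outside $\Sigma_1$, the class $x_j$ ramifies at exactly one prime $q_{j,e}$ of each type $e$, and these primes are all distinct.
\item $\sum_{v\in\Sigma}x_j\cup\gamma_e(g_v)=\phi_j(\gamma_e)$ for all $e$.
\item $\sum_e\Delta_{q_{j,e}}(\Gamma_i)=\psi_j(c_i)$ for all $i$.
\item The group $V=\{y\in H^1(\cO_\Sigma,M):y\in W_v\text{ for all }v\in\Sigma\}$ lies in $\langle x_1,\dots,x_n\rangle+\sG_0$.
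\end{enumerate}
\end{lem}

\begin{proof}
\underline{Step 1: Characters.} Let $\mathcal Z_e$ be the model of $Z_e$ over the $\Sigma_1$-integers. The classes $\kappa(\Gamma_i)$ are independent modulo $\kappa(\sG)$. Indeed, if $\sum n_i\Gamma_i+\gamma\in\sB$, then doubling gives $\sum n_ic_i=0$ by Lemma \ref{lem:unram}(1). So there is a linear form $\lambda_j=(\lambda_{j,e})$ on the finite group $\bigoplus_eH^1(\mathcal Z_e,\Z/2)$ with
\[
\lambda_j(\kappa\Gamma_i)=\psi_j(c_i),\qquad\lambda_j(\kappa\gamma)=\phi_j(\gamma)+\bar x_j\cup\gamma
\]
for all $\gamma\in\sG$ defined over $\cO_{\Sigma_1}$.

By Chebotarev's theorem, choose prime elements $\pi_{j,e}$ of the $\Sigma_1$-integers of $K_e$ whose residue symbols agree with $\lambda_{j,e}$ on $\Sigma_1$-units. We take them of large norm and of degree one over distinct primes $q_{j,e}$ of $L$. By Hilbert reciprocity, the condition depends only on the square classes of $\pi_{j,e}$ above $\Sigma_1$, which we now fix. By the Lang--Weil estimates there is a matrix of type $e$ at $q_{j,e}$ such that evaluation at its reduction is $\lambda_{j,e}$.

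Put $n_{j,e}=\Cor(\pi_{j,e}\otimes m_e)$. For $y\in H^1(\cO_{\Sigma_1},M)$, the pairing of $\sum_en_{j,e}$ with $y$ in $\bH$ is $\lambda_j(\kappa y)=\bar x_j\cup y$. By Poitou--Tate duality there is $x'_j\in H^1(\cO_{\Sigma_1},M)$ such that $x_j=x_j'+\sum_en_{j,e}$ lifts $\bar x_j$.

\underline{Step 2: Local conditions.} Each $x_j$ lies in $W^+_{q_{i,e}}$. Let $\epsilon(i,e;j)=\Delta_{q_{i,e}}(x_j)$. Reciprocity for $Q_{g_0}(x_j)$, together with Lemma \ref{lem:Q}, gives
\[
\sum_e\epsilon(j,e;j)=\lambda_j(\kappa\gamma_Q)+\bar x_j\cup\gamma_Q+\bQ(\bar x_j)=0.
\]
For $i\ne j$, reciprocity for $x_i\cup x_j$ gives $\sum_e\epsilon(i,e;j)+\sum_e\epsilon(j,e;i)=\bar x_i\cup\bar x_j=0$.

Join $e$ and $e'$ by an edge if $m_e$ pairs nontrivially with $m_{e'}$ or with its conjugate. The vertex $0$ is joined to all the others, and $\{i,j\}$ is joined to $\{i,j'\}$. So this graph is connected and contains a triangle, and hence its bipartite double cover is connected too.

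If $e$ and $e'$ are not joined, then $n_{j,e'}$ contributes a fixed amount to $\epsilon(i,e;j)$. If they are joined, then $\Delta_{q_{i,e}}(n_{j,e'})$ and $\Delta_{q_{j,e'}}(n_{i,e})$ have a sum fixed by reciprocity. Choosing the primes in succession, we can prescribe one of the two by a congruence on the later prime. Thus we can change $\epsilon(i,e;j)$ and $\epsilon(j,e';i)$ simultaneously, without changing anything else. By connectedness and the two parity relations, we can make all the $\epsilon(i,e;j)$ zero. This gives (1). Then (2) and (3) follow from \eqref{eq:hyp}, \eqref{eq:Delta} and the definition of $\lambda_j$.

\underline{Step 3: Removing the other classes.} Let $y\in V$, and suppose that $y_e\notin\langle x_{1,e},\dots,x_{n,e}\rangle$ for some $e$. Choose a prime of $K_e$ of degree one at which all $x_{j,e}$ are squares and $y_e$ is not. Add the prime $q$ below it to $\Sigma$, with a matrix of type $e$. Properties (1)--(3) persist. By reciprocity with $y$, the classes in the new group $V$ are unramified at $q$. So the new $V$ is a subgroup of the old one that does not contain $y$.

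After finitely many steps, every $y\in V$ satisfies $y_e=\prod_jx_{j,e}^{a_{j,e}}$ for all $e$. For $e\ne0$, comparing valuations above $q_{j,0}$ gives $a_{j,e}=\partial_{q_{j,0}}(y)$, which is independent of $e$. Subtracting a combination of the $x_j$, we may assume that $y_e=1$ for all $e\neq0$. The $m_e$ with $e\ne0$ and their conjugates span $M$, so $y$ vanishes over $K$. Then $y_0$ is unramified outside $\Sigma_1$ and is a product of the $x_{j,0}$. Since $x_{j,0}$ alone ramifies at $q_{j,e}$ for $e\ne0$, we get $y_0=1$. Hence $y\in\sG_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:K3}}\mbox{}

\underline{Step 1: The auxiliary classes.} Put $\bW'=(B+\bW)^\perp=B^\perp\cap\bW$. We apply Lemma \ref{lem:aux} to four kinds of data $(\bar x,\phi,\psi)$.
\begin{itemize}
\item[(a)] The $\bar x$ are elements of $B^\perp$ forming a basis of $(B^\perp+B+\bW)/(B+\bW)$. They define independent linear forms on $\bW'$. Adding elements of $\bW'$, we can therefore make $\bQ$ vanish on their span. We take $\phi=0$, and any $\psi$ with $\psi(c)=\bar x\cup(\theta_1(R_v))_v$.
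\item[(b)] The $\phi$ form a basis of the dual of $\sG/(H^1(L,M)+\sH+\langle\gamma_Q\rangle)$, and $\psi=0$. Since $\sG_0/\sH$ embeds in $\bH/\bW$, there is $\bar x\in\bW$ inducing $\phi$ on $\sG_0$. Adding an element of $\bW'$, we make it orthogonal to the classes of kind (a).
\item[(c)] There is one class with $\bar x=0$, $\phi=0$ and $\psi=0$.
\item[(d)] We have $\bar x=0$ and $\phi=0$. The $\psi$ vanish on $c$ and restrict to a basis of the dual of $H_0/\langle c\rangle$.
\end{itemize}
We obtain $\Sigma$, matrices $(g_v)_{v\in\Sigma}$ and classes $x_j$. By Lemma \ref{lem:aux}(4), the group $V$ is spanned by the classes of kinds (b), (c), (d) and the constant classes in $\sH$.

The $\Sigma$-units $x_{j,0}$ are independent modulo squares, and $\cO_\Sigma$ is principal. So we can choose $d_v\in L_v^\times$ such that $\sum_{v\in\Sigma}(d_v,x_{j,0})_v$ is $1$ for the class of kind (c) and $0$ for all the others.

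\underline{Step 2: Four curves.} By strong approximation, choose $h,h'\in SL_2(\cO_\Sigma)$ close to $1$ at the noncomplex places of $\Sigma$ and outside a given proper closed subset of $SL_2\times SL_2$. For a matrix $g$ put
\[
g_1=g,\qquad g_2=gh,\qquad g_3=h'g,\qquad g_4=h'gh.
\]
The $32$ forms $\ell_e(g_i)$ with $e\ne0$ satisfy the first assumption of Proposition \ref{prop:primes}. Indeed, a common zero of two of them is a curve of bidegree $(1,1)$ through four points $(\alpha,\beta)$, $(\bar\alpha,\bar\beta)$, $(\alpha',\beta')$, $(\bar\alpha',\bar\beta')$. This forces the four first coordinates and the four second coordinates to be distinct and to have the same cross-ratio. For forms attached to the same $g_i$ this contradicts $j(E_1)\ne j(E_2)$. In the other cases it is excluded by the choice of $h,h'$. The second assumption holds because the residue fields are large.

Fix $e^*\ne0$ and a prime element $\pi^*$ of the $\Sigma$-integers of $K$ that is a square at all places above $\Sigma$. We take it of large norm and of degree one over a prime $q^*$. Put $n^*=\Cor(\pi^*\otimes m_{e^*})$. Choose a matrix at $q^*$ for which $g_1$ has type $e^*$ with $\tau_{e^*}$ a nonresidue, while $g_2,g_3,g_4$ are good. Put $d_{q^*}=1$.

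Apply Proposition \ref{prop:primes} with the set $\Sigma\cup\{q^*\}$. The four resulting matrices $g_i$ are admissible and close to $g_v$ for $v\in\Sigma$. Outside $\Sigma\cup\{q^*\}$, each has one bad prime of each type $e\ne0$, and two bad primes $(d)$ and $(d')$ of type $0$. We call these its ten \emph{final} primes. By reciprocity and Lemma \ref{lem:aux}(2), the sum of $\Delta_q(x_j)$ over the final primes of type $e$ is $\phi_j(\gamma_e)$. Moreover $\Delta_{(d)}(x_j)=1$ exactly for the class of kind (c).

Let $\gamma^*\in\gamma_Q+H^1(\cO_\Sigma,M)$ lie in $W_v$ for all $v\in\Sigma$. If there is no such class, we put $g=g_2$ and omit $\gamma^*$ from Step 3. Otherwise, let $n_e$ be the coefficient of $\gamma_e$ in $\gamma^*$. By Lemma \ref{lem:Q}, $\kappa_e(\gamma^*)$ is $\tau_e$ times a $\Sigma$-unit. Define
\[
s_i=\sum_{q\notin\Sigma}\partial_q(\gamma^*(g_i))\,\Delta_q(\gamma^*(g_i)).
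\]
We claim that $s_1+s_2+s_3+s_4=0$. For $e\ne0$, by \eqref{eq:tau}, the primes of type $e$ contribute $n_e$ times the Jacobi symbol of $b_e\det g$ modulo $\ell_e(g_i)$, where $b_e$ is a fixed $\Sigma$-unit. By Hilbert reciprocity in $K$, this symbol is the symbol of $N_{K/L}\ell_e(g_i)$ modulo $\det g$, plus terms at $\Sigma$ that are independent of $i$. Modulo a prime dividing $\det g$, the matrix $g_i$ has rank one. Then each of $\ell_e(g_i)$ and $\tau_0(g_i)$ is a product of two factors. One depends only on whether $h$ occurs in $g_i$, and the other only on whether $h'$ does. So the product over the four matrices is a square, which proves the claim.

Hence either $s_i=1$ for some $i\ge2$, or $s_1=0$. From now on $g$ denotes $g_i$ in the first case and $g_1$ in the second.

\underline{Step 3: The Selmer group.} We show that $\Sel(J_g)$ is spanned by $\sH$ and the classes of kind (d). These lie in $\Sel(J_g)$ by Step 2. Here and below we use that all $\Sigma$-units are squares modulo $\pi^*$, so that $\Delta_{q^*}$ vanishes on $H^1(\cO_\Sigma,M)$.

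Let $y\in\Sel(J_g)$. Reciprocity with the class of kind (c) gives $\partial_{(d)}(y)=\partial_{(d')}(y)$. So $y=\gamma(g)+\nu n^*$, where $\gamma\in\sG$ is defined over $\cO_\Sigma$, and $\nu=0$ unless $g=g_1$. The class $\gamma$ lies in $W_v$ for $v\in\Sigma$. By Lemma \ref{lem:aux}(2), it is killed by the forms $\phi$ of kind (b). Modifying $y$ by an element of $\sH$, we get
\[
y=x+\mu\gamma^*(g)+\nu n^*,\qquad x\in V,\quad\mu\in\F_2.
\]
If $g=g_1$, then $\Delta_{q^*}(\gamma^*(g))=\Delta_{q^*}(n^*)=1$ by \eqref{eq:Delta}, so $\nu=\mu$. Reciprocity for $y\cup\gamma^*(g)$ gives
\[
0=\sum_{q\notin\Sigma}\partial_q(y)\Delta_q(\gamma^*(g))=\mu s_i+\nu,
\]
where $g=g_i$. In both cases of Step 2 the right side equals $\mu$. So $\mu=\nu=0$ and $y\in V$. Finally, $\Delta_q(y)=0$ at the final primes. The forms $\phi$ of kind (b) are independent, so $y$ has no component of kind (b). The condition at $(d)$ then excludes the class of kind (c).

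\underline{Step 4: The Cassels--Tate pairing.} Let $H'$ be the span of the classes of kind (d). By Step 3, $H\oplus H'$ surjects onto $\Sha(J_g)[2]$. By \eqref{eq:CT} and Lemma \ref{lem:aux}(3), a class $x_j$ of kind (d) pairs with $H$ through $\psi_j$. So an element of the radical of $H\oplus H'$ has no component in $H'$, as one sees by pairing it with $H_0$. It therefore lies in $H_0$, and pairing with $H'$ shows that the radical is $\langle c\rangle$.

By (F), the $2$-primary part of $\Sha(J_g)$ is finite with a nondegenerate alternating pairing, so it has the form $A\oplus A$. The radical of the pairing on $\Sha(J_g)[2]$ is $\Sha(J_g)[2]\cap2\Sha(J_g)$, which has even dimension. It is generated by the image of $c$, so that image is zero. Thus $\Pic^1_{C_g}$ has an $L$-point $R$. Since $C_g$ has points everywhere locally, every such point is represented by a divisor.

\underline{Step 5: Approximation.} Let $\rho=(\theta_1(R)-\theta_1(R_v))_v\in\bW$ be the family of Kummer classes of the $R-R_v$. A class $x_j$ of kind (a) lies in $W_q$ for every $q\notin\Sigma_1$. Reciprocity for $\theta_1(R)\cup x_j$ and Lemma \ref{lem:aux}(3) give $\bar x_j\cup\theta_1(R)=\psi_j(c)$. That is, $\bar x_j\cup\rho=0$. Also $\rho$ is orthogonal to $B$, by Lemma \ref{lem:unram}(1), because both $R$ and $(R_v)$ are orthogonal to $\omega$ and $\pi^*\beta$. Hence $\rho$ is orthogonal to $B^\perp$, so it is the image of some $\gamma\in\sG_0$.

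By Lemma \ref{lem:unram}(1) and Step 4, there is $\tilde\gamma\in\Pi$ such that $\gamma(g)-[\tilde\gamma](g)$ is the Kummer class of a point of $J_g(L)$. Subtract this point from $R$. For $v\in\Sigma_1$, the class of $R-R_v$ in $H^2((C_g)_{L_v},\mu_2)$ is then the restriction of $\tilde\gamma$ modulo $\Br(L_v)[2]$. Pushing forward to $Y$ proves the theorem.\qed

\section{The Local-to-Global Principle on the Enriques Surface}

\begin{thm}\label{thm:main}
Assume \textup{(F)}, and let $S$ be an Enriques surface of Lieberman type over $k$. Every family $(z_v)\in\prod_vA_0(S_{k_v})$ orthogonal to $\Br(S)$ comes from $A_0(S)$. Consequently the complex \textup{(E)} is exact for $S$.
\end{thm}

\begin{proof}
The last assertion follows from the first. Indeed, an element of the middle term of (E) orthogonal to $\Br(k)$ has degree zero at every place after subtracting a $\widehat\Z$-multiple of $o$. By Proposition \ref{prop:local} it then lies in $\prod_vA_0(S_{k_v})$.

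The classes $\delta(z_v)$ are unramified for almost all $v$. Since $(z_v)$ is orthogonal to all $(e,f)$, there is $u_0\in k^\times$ with $\delta(z_v)=u_0$ for all $v$. Let $\Sigma$ be any finite set of places so large that:
\begin{itemize}
\item $u_0$ is a $\Sigma$-unit;
\item $X\to S$ extends to an \'etale cover of smooth projective $\cO_\Sigma$-schemes, to which $\beta$ and the relation $\dv\sqrt f=\mathcal N+\sigma\mathcal N$ extend;
\item both twists of $X$ have points over every finite extension of every residue field of $\cO_\Sigma$;
\item $\Sigma$ contains an odd place $v_1$, split in $k'$, with a point $P_1\in S^\circ(k_{v_1})$ at which $f$ is a nonsquare unit.
\end{itemize}
We construct a twist $Y$ by a polynomial approximation in the manner of Salberger \cite{Sal}.

\underline{Step 1: Local data.} Call a point of $S^\circ(k_v)$ \emph{trivial} if it is so close to $o$ that it is rationally equivalent to $o$; such points exist by Proposition \ref{prop:local}. The value of $f$ at a trivial point is a square. Since $2A_0(S_{k_v})=0$, for a large even integer $n$ the classes $z_v+no$ with $v\in\Sigma$ are represented by sums $\sum_jP_{v,j}$ of closed points of $S^\circ_{k_v}$. We may assume that each sum contains at least two trivial points, that it contains a nonreal point when $v$ is real, and that it contains $P_1$ twice when $v=v_1$.

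Choose $t_{v,j}\in k_v(P_{v,j})^\times$ and put $u_{v,j}=f(P_{v,j})/t_{v,j}^2$. Let $p_v$ be the product of the characteristic polynomials of the $u_{v,j}$ over $k_v$. It is monic of degree $n$. For a general choice, adjusted at the trivial points, it is separable and has constant term $u_0$. We can also arrange that
\begin{equation}\label{eq:omega}
\sum_{v\in\Sigma}\sum_j(u_{v,j},t_{v,j})=0.
\end{equation}
Indeed, multiplying $t$ by a uniformizer at one copy of $P_1$, and dividing it by the same element at a trivial point, changes this sum and preserves the constant term.

\underline{Step 2: The twist.} Choose a large place $v_2\notin\Sigma$ split in $k'$, and a monic irreducible polynomial of degree $n$ over its residue field with constant term $u_0$. Fix an archimedean place $v_\infty$. By strong approximation there is a monic $p\in\cO_\Sigma[T]$ of degree $n$ with $p(0)=u_0$ that has this reduction at $v_2$ and is close to $p_v$ for $v\in\Sigma\setminus\{v_\infty\}$.

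If $v_\infty$ is real, let $p_\infty$ be $p_{v_\infty}$ with the factors of two trivial points removed. We can require in addition that
\[
p=T^n+u_0-A\,T\,p_1(T),
\]
with $A>0$ large and $p_1$ close to $p_\infty$, since these polynomials contain arbitrarily large boxes. Then $n-2$ roots of $p$ are close to those of $p_\infty$, and the other two are positive.

Let $L=k[T]/(p)$ and let $u$ be the class of $T$. Then $u$ is a $\Sigma$-unit of norm $u_0$, and $L$ has a complex place. The conditions at $v_2$ and $v_1$ show that $L\otimes k'$ is a field in which $u$ is not a square. So $(L,u)$ is general.

For noncomplex $v\in\Sigma$, the places $w\mid v$ of $L$ correspond to the points $P_{v,j}$. Each $P_{v,j}$ lifts to a point $R_w\in Y(L_w)$ with $\omega(R_w)=(u_{v,j},t_{v,j})$. At all other places $Y$ has points, and $\omega$ and $\pi^*\beta$ vanish on them. The resulting adelic point is orthogonal to $\omega$ by \eqref{eq:omega}, and to $\pi^*\beta$ by the hypothesis on $(z_v)$. Theorem \ref{thm:K3}, applied to the places above $\Sigma$, gives $R$ and $\tilde\gamma$. Put
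\[
z=\pi_*R-no\in A_0(S).
\]
Then $\delta(z)=N_{L/k}(u)=u_0$. Replacing $(z_v)$ by $(z_v-z)$ and starting again, we may assume that $u_0=1$.

\underline{Step 3: The local classes.} We claim that now $z=z_v$ for all $v\in\Sigma$. If $D$ or $D'$ is not a square in $k_v$, this follows from $\delta(z)=\delta(z_v)$ and Proposition \ref{prop:local}. Otherwise $\Lambda$ is defined over $k_v$ and $C=\pi^*\Lambda$. Since $Y\to S_L$ has degree $2$, the map $\pi_*$ kills $\pi^*\tilde\beta$ and the constant classes. By the projection formula, $\cl(z-z_v)$ is either $0$ or $\pi_*\tilde\omega\cup\Lambda$.

The image of $\pi_*\tilde\omega\in H^2(S,\mu_2)$ in $\Br(S)$ is
\[
\Cor_{L/k}(u,-t^2)=\Cor_{L/k}(u,-f/u)=(u_0,f)=0.
\]
So $\pi_*\tilde\omega$ is the class of a divisor on $S$. Geometrically $\tilde\omega$ is a divisor class, so this divisor lies in $\pi_*\Pic(\overline X)+2\Pic(\overline S)=\pi_*\Pic(X)$. Thus $\pi_*\tilde\omega\cup\Lambda$ is the class of the pushforward of a zero-cycle supported on $\Xi_{k_v}$. Such a cycle is rationally equivalent to a multiple of $o$. As $z-z_v$ has degree zero, we get $\cl(z-z_v)=0$ in either case. The claim follows from Proposition \ref{prop:local}.

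Finally, $\Sigma$ was arbitrarily large and $A_0(S)$ is finite. So a single class $z$ works for all $v$.
\end{proof}

\begin{cor}\label{cor:descent}
Assume \textup{(F)}, and suppose that $\Br(S)=\Br_1(S)$. This holds, for example, if $D$ or $D'$ is not a square in $k$. Then $u\in k^\times$ lies in $\delta(A_0(S))$ if and only if it lies in $\delta(A_0(S_{k_v}))$ for all $v$.
\end{cor}
\begin{proof}
A family $(z_v)$ with $\delta(z_v)=u$ for all $v$ is orthogonal to every $(e,f)$ by Hilbert reciprocity. Now apply Lemma \ref{lem:BrS} and Theorem \ref{thm:main}.
\end{proof}

\section{Examples and Application to Weak Approximation}\label{sec:examples}

We assume (F) in this section. Let $S$ be the Enriques surface over $\Q$ attached to
\[
E_1:y^2=x(x-9)(x-169),\qquad E_2:y'^2=x'(x'-121)(x'-169),
\]
with $P$ and $Q$ equal to $(0,0)$. Jaklitsch \cite[Section 5]{Jak} found a nonzero class $z_{13}\in A_0(S_{\Q_{13}})$ pushed forward from $E_1\times E_2$. It comes from $X$, so $\delta(z_{13})=1$. Since $-aa'=-33^2$ is not a square, $\Br(S)=\Br_1(S)$ by \cite[Theorem 3.8]{Jak}. Theorem \ref{thm:main} now gives a class in $A_0(S)$ that equals $z_{13}$ over $\Q_{13}$ and vanishes over every other completion of $\Q$.

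\subsection{Remark on Weak Approximation}
Harari and Skorobogatov \cite{HaSk} consider the quotients of K3 surfaces
\[
y^2=(x^2-a)(x^2-ab^2)(t^2-a)(t^2-ac^2)
\]
by the involution $(x,t,y)\mapsto(-x,-t,-y)$, where the two curves of genus $1$ have geometrically non-isogenous Jacobians. For suitable $a,b,c\in\Q$, they find an adelic point of the quotient that is orthogonal to the Brauer group but is not a limit of rational points.

The twist of this K3 surface by $a$ is the Kummer surface $ay^2=(x^2-1)(x^2-b^2)(t^2-1)(t^2-c^2)$. So the quotient is of Lieberman type. By Theorem \ref{thm:main}, there is a zero-cycle of degree $1$ over $\Q$ that is rationally equivalent to their adelic point at every place. Their obstruction comes from the algebraic Brauer class of the K3 cover, which is $\omega$. It disappears for zero-cycles because the value of $\omega$ can be changed by changing the pair $(L,u)$, as in \eqref{eq:omega}.

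\end{document}
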